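\documentclass[draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsfonts,cite}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title{On the Reliability Function of Distributed Hypothesis Testing: The Binary Symmetric and Gaussian Cases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The reliability function of distributed hypothesis testing with side information at the detector is determined for the doubly symmetric binary source. The result gives the whole tradeoff between the two error exponents, at every rate and for every pair of crossover probabilities in $(0,1)$, for both fixed-rate and variable-rate codes. For the bivariate Gaussian source, the Stein exponent is determined at every rate and for every pair of correlation coefficients in $(-1,1)$. A single quantizer followed by Slepian-Wolf binning is optimal when the two correlations have the same sign, and the quantizer alone is optimal when they have opposite signs. The converses rest on a sharp bound on the divergence between the outputs of two channels driven by the same arbitrary input.
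\end{abstract}

\section{Introduction}

An encoder observes $X^n$ and describes it at rate $R$ to a receiver that holds a correlated sequence $Y^n$. If the receiver must reproduce $X^n$, this is Slepian-Wolf coding \cite{SW73}. Chen, He, Jagmohan, and Lastras-Monta\~no \cite{CHJL} showed that the best error exponent of variable-rate Slepian-Wolf coding is that of a constant composition channel code, whose codewords are the sequences in one bin. This determines the exponent near the Slepian-Wolf limit. At high rates it leads to a packing problem that is open even for the binary symmetric channel (see \cite{BM05}).

Suppose instead that the receiver must decide which of two joint distributions produced $(X^n,Y^n)$. This is the distributed hypothesis testing problem of Ahlswede and Csisz\'ar \cite{AC86}. Weinberger and Kochman \cite{WK19} showed that it, too, reduces to a question about a single bin. Ahlswede and Csisz\'ar found the Stein exponent for testing against independence, and Rahman and Wagner \cite{RW12} for testing against conditional independence. Otherwise the problem has remained open, with few exceptions, even for its two standard examples, the doubly symmetric binary source and the bivariate Gaussian source. Achievable exponents have been obtained by quantization \cite{Han87,HK89} and by quantization with binning \cite{SHA94,HK18,WK19,KW23}. Converse bounds appear in \cite{RW12,HLPS19,WG24}. To our knowledge these bounds meet only in special cases, and for the Gaussian source a gap remains even in the slope at zero rate \cite{KW24}.

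We shall settle both examples. For the binary source we find the entire region of achievable pairs of exponents, and for the Gaussian source the Stein exponent. There is no critical rate beyond which the answer is unknown. The Stein exponent has three regimes, in each of which the encoder quantizes $X$ to a variable $U$. Information quantities below refer to the null hypothesis.
\begin{enumerate}
\item If the two correlations have opposite signs, binning is useless and the rate is $I(U;X)$.
\item If they have the same sign and the alternative is more weakly correlated, the rate is $I(U;X|Y)$ plus the exponent. Thus the 1994 bound of Shimokawa, Han, and Amari \cite{SHA94} is tight here.
\item If they have the same sign and the alternative is more strongly correlated, the rate is $I(U;X|Y)$.
\end{enumerate}

The coding schemes are known; our contribution is the converse. We do not single-letterize by a chain rule. We move the two output distributions of a bin along the noise semigroup at different speeds, and bound the growth of their divergence by the entropy production. Several ingredients are borrowed. Differentiating a divergence along an evolution is Yau's relative entropy method \cite{Yau91}, and the Ornstein-Uhlenbeck semigroup was applied to the present problem in \cite{HLPS19}. The speed we use is that of a one-letter Schr\"odinger bridge \cite{Leonard14}. Entropy production is expressed through extrinsic estimates as in \cite{MMRU09}, and it is compared with that of a memoryless input by a single-crossing argument in the spirit of \cite{GWSV11,PS19}.

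Section \ref{prelim} gives the definitions and the known achievable region. Section \ref{binary} determines the reliability function for the binary source. Section \ref{stein} gives the Stein exponent for both sources. Section \ref{example} works out some consequences, and Section \ref{conclusion} lists what remains open. Logarithms are natural.

\section{Distributed Hypothesis Testing and Slepian-Wolf Binning}\label{prelim}

We call $(X,Y)$ a \textit{standard pair} with correlation $\rho$ if $\mathbb{E}XY=\rho$ and either both variables are uniform on $\{-1,1\}$ (the binary source) or they are jointly Gaussian with zero means and unit variances (the Gaussian source). Let $K_\rho$ be the channel from $X$ to $Y$. Following $K_\rho$ by $K_{\rho'}$ gives $K_{\rho\rho'}$. Under hypothesis $j\in\{0,1\}$, the pairs $(X_i,Y_i)$ are independent standard pairs with correlation $\rho_j\in(-1,1)$, where $\rho_0\neq\rho_1$.

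A variable-rate encoder maps $X^n$ to a word $M$ of a finite binary prefix code. Its rate $R_n$ is the expected length of $M$ divided by $n\log_2e$, and is the same under both hypotheses. The detector accepts hypothesis $0$ if $Y^n$ lies in a set $\mathcal{B}_M$. Let $P_{e,j}$ be the error probability under hypothesis $j$.

\begin{definition}\label{def}
A pair $E_0,E_1\geq0$ is achievable at rate $R>0$ if for every $\delta>0$ there is a sequence of encoders and detectors with $\limsup_n R_n\leq R+\delta$ and
\[
P_{e,j}\to0,\qquad \liminf_{n\to\infty}-\frac1n\log P_{e,j}\geq E_j-\delta,\qquad j=0,1.
\]
The set of achievable pairs is denoted by $\mathcal{E}(R)$, and its upper boundary is the reliability function. The Stein exponent is $\theta(R)=\sup\{E_1:(0,E_1)\in\mathcal{E}(R)\}$.
\end{definition}

Let $c(a)$ be the mutual information of a standard pair with correlation $a$. It equals $\log2-H_b(\frac{1-a}{2})$ for the binary source, where $H_b$ is the binary entropy, and $-\frac12\log(1-a^2)$ for the Gaussian source. We take $a\in[0,1]$ in the first case and $a\in[0,1)$ in the second. Put
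\[
\Delta(a,\rho)=c(a)-c(a\rho).
\]
This is $I(U;X|Y)$ for a Markov chain $U-X-Y$ of standard pairs with correlations $a$ and $\rho$. It is strictly increasing in $a$ for $|\rho|<1$.

For $|b|,|\rho|<1$ define, for the binary source,
\begin{equation}\label{Thetab}
\Theta(a,b;\rho)=\max_{|t|<1}\,[\ell(b,t)-\ell(a,\rho t)],\qquad \ell(m,t)=\tfrac12\log(1-t^2)+m\artanh t,
\end{equation}
and for the Gaussian source,
\begin{equation}\label{Thetag}
\Theta(a,b;\rho)=\min_z\left[\frac{\rho(\rho-z)}{1-\rho^2}+\frac12\log\frac{(1-\rho^2)(1-a^2)}{1-a^2-b^2-z^2+2abz}\right].
\end{equation}
In (\ref{Thetag}), $z$ ranges over the values for which the last denominator is positive. In both cases $\Theta$ is Han's exponent \cite{Han87}: the minimum of $D(P_{UXY}\|P_{UX}K_\rho)$ when $(U,X)$ and $(U,Y)$ are standard pairs with correlations $a$ and $b$. It is continuous, it is convex in $b$, it vanishes exactly at $b=a\rho$, and $\Theta(a,-b;-\rho)=\Theta(a,b;\rho)$.

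Formula (\ref{Thetab}) is a Chernoff exponent. Indeed, if $u^n,x^n\in\{-1,1\}^n$ satisfy $\langle u^n,x^n\rangle=na$ and $Y^n\sim K^n_\rho(\cdot|x^n)$, then
\begin{equation}\label{chernoff}
\mathbb{E}\,e^{n\ell(\langle u^n,Y^n\rangle/n,\,t)}=\mathbb{E}\prod_i(1+tu_iY_i)=e^{n\ell(a,\rho t)}.
\end{equation}
The maximizing $t$ in (\ref{Thetab}) has the sign of $b-a\rho$.

By exchanging the hypotheses and changing the sign of $Y$, we may assume in the study of $\mathcal{E}(R)$ that $\rho_0>\rho_1$ and $\rho_0>0$. For the binary source, let $\mathcal{E}^*(R)$ be the set of pairs $E_0,E_1\geq0$ such that, for some $a\in[0,1]$ and $\rho\in[\rho_1,\rho_0]$,
\begin{equation}\label{region}
E_0\leq\Theta(a,a\rho;\rho_0),\qquad E_1\leq\Theta(a,a\rho;\rho_1),\qquad
R\geq\begin{cases}\Delta(a,\rho)+E_1&\text{if }\rho_1\geq0,\\ c(a)&\text{if }\rho_1<0.\end{cases}
\end{equation}

\begin{proposition}\label{prop:ach}
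For the binary source, every point of $\mathcal{E}^*(R)$ is achievable with fixed-rate codes.
\end{proposition}
Remark: The scheme is quantization, binning, and a threshold test, as in \cite{SHA94,HK18,WK19}. Its short analysis is included in Appendix \ref{app:ach}.

\section{Binary Symmetric Source: The Reliability Function}\label{binary}

\begin{theorem}\label{thm1}
For the binary source, $\mathcal{E}(R)=\mathcal{E}^*(R)$ for every $R>0$.
\end{theorem}
Remark: In particular, for this source neither variable-rate coding, time sharing, expurgation, nor layered quantization can improve on (\ref{region}).

The theorem follows from an inequality for a single bin. Let $\mu$ be any distribution on $\{-1,1\}^n$. For $r\in[-1,1]$ let $p_r$ be the output distribution of $K_r^n$ with input $\mu$, so that $p_0$ is uniform. Define
\[
G(r)=\frac1nD(p_r\|p_0)=\log2-\frac1nH(p_r).
\]
Given $\rho\in[0,1)$, define $a,\bar a,b\in[0,1]$ by
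\begin{equation}\label{params}
\Delta(a,\rho)=G(1)-G(\rho),\qquad c(\bar a)=G(1),\qquad c(b)=G(\rho).
\end{equation}
The first equation has a solution because $0\leq H(p_\rho)-H(\mu)\leq nH_b(\frac{1-\rho}2)=n\Delta(1,\rho)$. Mrs.~Gerber's lemma \cite{WZ73} states that $b\leq\bar a\rho$.

\begin{theorem}\label{thm2}
Let $0\leq\rho<1$, $|\rho'|<1$, and $d=\frac1nD(p_\rho\|p_{\rho'})$. Then
\begin{enumerate}
\item $d\leq\Theta(a,a\rho;\rho')$ if $\rho'\geq0$;
\item $d\leq G(\rho)$ if $0\leq\rho'\leq\rho$;
\item $d\leq\Theta(\bar a,b;\rho')$ if $\rho'\leq0$ or $\rho'\geq\rho$.
\end{enumerate}
\end{theorem}
Remark: Part 1) is the main point. It says that, among inputs whose entropy grows by a given amount under $K_\rho^n$, the uniform distribution on a Hamming sphere asymptotically separates $K_\rho^n$ from $K_{\rho'}^n$ best. The case $\rho'<0$ of part 3) is an entropic version of the sharp reverse small-set expansion theorem \cite{YAC24,Yu21}. We give a proof of it by the same method.

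The proof of Theorem \ref{thm2} uses a one-letter cost function. Let $\psi(m)=m\artanh m$. For $v\in\mathbb{R}$ and $\sigma\geq0$, define $\Phi(v,\sigma)$ by
\begin{equation}\label{Phi}
\Phi(v,\psi(m))=\frac12\max_{\xi\in\mathbb{R}}\,[vm\xi-m\sinh\xi-\cosh\xi+1],\qquad |m|<1.
\end{equation}
This is legitimate since the right side is even in $m$ and $\psi$ maps $[0,1)$ bijectively onto $[0,\infty)$.

\begin{proposition}\label{prop:Phi}
\begin{enumerate}
\item $\Phi(v,\sigma)$ is nondecreasing and concave in $\sigma$.
\item $\Phi$ is convex in $v$, and at $\sigma=\psi(m)$ it satisfies $v\,\partial_v\Phi-\Phi=\frac12\big(\sqrt{1+(v^2-1)m^2}-1\big)$.
\item $\Phi(-v,\sigma)=\Phi(v,\sigma)+v\sigma$.
\item Let $T>0$, $m_0\in[0,1)$, $|m_T|<1$, and $m(s)=[m_0\sinh(T-s)+m_T\sinh s]/\sinh T$, not identically zero. Then
\[
\int_0^T\Phi\big(-\dot m/m,\psi(m)\big)\,ds\leq\Theta(m_0,m_T;e^{-T}).
\]
\end{enumerate}
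\end{proposition}
\begin{IEEEproof}
See Appendix \ref{app:Phi}.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm2}]
The idea is to start two copies of $\mu$, let one relax at unit speed to $p_{\rho'}$, and drive the other to $p_\rho$ in the same time. The divergence created on the way is controlled by the entropy production. A memoryless input spreads its entropy production most evenly over the noise levels, and by concavity this is the most costly case.

All quantities are continuous in $(\mu,\rho,\rho')$. We may therefore assume that $\mu$ is strictly positive and not uniform, that $\rho>0$, and that $\rho'\neq0$. Then $a,\bar a,b\in(0,1)$.

\textit{Step 1: growth of the divergence.} For $y\in\{-1,1\}^n$ let $y^{(i)}$ be $y$ with coordinate $i$ flipped, and put $(Lf)(y)=\frac12\sum_i[f(y^{(i)})-f(y)]$. The operator $L$ is symmetric and $r\,\partial_rp_r=-Lp_r$. For $Y^n\sim p_r$ let $m_i=\mathbb{E}[Y_i|Y_j,j\neq i]$, and define
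\[
\sigma(r)=\frac1n\sum_{i=1}^n\mathbb{E}\,\psi(m_i).
\]
This function is even in $r$. The two ends of an edge of the cube in direction $i$ have conditional probabilities $(1\pm m_i)/2$. Summing over edges gives
\begin{equation}\label{production}
rG'(r)=-\frac1n\sum_yp_r(y)(L\log p_r)(y)=\sigma(r).
\end{equation}
Likewise $r\frac{d}{dr}c(ar)=\psi(ar)$.

Let $r:[0,T]\to[-1,1]$ be continuous and piecewise smooth, with $r(0)=1$ and finitely many zeros. Call $v=-\dot r/r$ its speed. Put $p=p_{r(s)}$, $q=p_{e^{-s}}$, and $g=\log(p/q)$. Since $\partial_sp=vLp$ and $\partial_sq=Lq$,
\[
\frac{d}{ds}D(p\|q)=\sum_yp(y)\big[vLg-e^{-g}Le^{g}\big](y)
=\frac12\sum_{i=1}^n\mathbb{E}\big[vm_i\xi_i-m_i\sinh\xi_i-\cosh\xi_i+1\big].
\]
Here $\xi_i$ is the value of $g$ at $y_i=-1$ minus its value at $y_i=1$, the other coordinates being those of $Y^n$. By (\ref{Phi}), Proposition \ref{prop:Phi}.1, and Jensen's inequality, the derivative is at most $n\Phi(v,\sigma(r))$. Hence
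\begin{equation}\label{flow}
\frac1nD(p_{r(T)}\|p_{e^{-T}})\leq\int_0^T\Phi\big(v(s),\sigma(r(s))\big)\,ds.
\end{equation}

\textit{Step 2: single crossing.} For $0<r<1$ define $\hat a(r)\in[0,1]$ by $\sigma(r)=\psi(r\hat a(r))$. We claim that $\hat a$ is nondecreasing.

We have $m_i=rB_i(r)$, where $B_i(r)$ is the conditional mean of $X_i$ given the outputs of $K_r^n$ in the other coordinates. Let $r<r'<1$. Since $K_r$ is a degraded version of $K_{r'}$, the variable $B_i(r)$ is a conditional expectation of $B_i(r')$. As $\psi$ is convex,
\[
\mathbb{E}\psi(rB_i(r))\leq\mathbb{E}\psi(rB_i(r')).
\]
Define the increasing function $\chi$ by $\chi(\psi(rx))=\psi(r'x)$ for $x\in[0,1]$. The power series of $\psi'$ has nonnegative coefficients, so $\log\psi'(e^t)$ is convex in $t$. Thus $\psi'(r'x)/\psi'(rx)$ is nondecreasing in $x$, which means that $\chi$ is convex. By Jensen's inequality,
\[
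\sigma(r')\geq\chi\Big(\frac1n\sum_i\mathbb{E}\psi(rB_i(r'))\Big)\geq\chi(\sigma(r))=\psi(r'\hat a(r)).
\]
This proves the claim.

\textit{Step 3: comparison with a memoryless input.} In this step we also allow $\rho=0$, in which case $a=\bar a$. For $T>0$ consider the path
\begin{equation}\label{path}
r(s)=\frac{\sinh(T-s)+\rho\sinh s}{\sinh T}.
\end{equation}
We shall show that
\begin{equation}\label{compare}
\int_0^T\Phi(v,\sigma(r))\,ds\leq\int_0^T\Phi(v,\psi(ar))\,ds.
\end{equation}

Write $\sigma_a(r)=\psi(ar)$. By (\ref{params}) and (\ref{production}),
\begin{equation}\label{balance}
\int_\rho^1[\sigma(r)-\sigma_a(r)]\frac{dr}{r}=0.
\end{equation}
So $\hat a(r_0)=a$ for some $r_0\in(\rho,1)$. By Step 2, $\sigma\leq\sigma_a$ on $(0,r_0]$ and $\sigma\geq\sigma_a$ on $[r_0,1)$.

The path satisfies $\ddot r=r$ and is convex. It descends once through $(\rho,1)$, passing each level $r$ with a speed $v_r>0$, and afterwards stays at or below $\rho$. On the later part, the left integrand in (\ref{compare}) is at most the right one by Proposition \ref{prop:Phi}.1. It remains to treat the descent.

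The quantity $S^2=1+(v^2-1)a^2r^2=1+a^2(\dot r^2-r^2)$ is constant along the path. With $S>0$, put
\[
F_r(x)=\frac{\Phi(v_r,x)+(S-1)/2}{v_r},\qquad w(r)=F_r'(\sigma_a(r)),\qquad r\in(\rho,1).
\]
By Proposition \ref{prop:Phi}.2, for every $v>0$,
\[
\Phi(v,\sigma_a(r))+\frac{S-1}2\geq v\,\partial_v\Phi(v_r,\sigma_a(r)),
\]
with equality at $v=v_r$. Hence $F_r(\sigma_a(r))\leq F_{r'}(\sigma_a(r))$ for all $r,r'\in(\rho,1)$. Concavity of $F_{r'}$ then gives
\[
F_r(\sigma_a(r))\leq F_{r'}(\sigma_a(r'))+w(r')[\sigma_a(r)-\sigma_a(r')].
\]
Adding the same inequality with $r$ and $r'$ exchanged shows that $w$ is nonincreasing. Consequently
\[
\frac{\Phi(v_r,\sigma(r))-\Phi(v_r,\sigma_a(r))}{v_r}\leq w(r)[\sigma(r)-\sigma_a(r)]\leq w(r_0)[\sigma(r)-\sigma_a(r)].
\]
On the descent $ds=|dr|/(rv_r)$, so integrating and using (\ref{balance}) proves (\ref{compare}).

\textit{Step 4: the three assertions.} Part 1) follows from (\ref{flow}), (\ref{compare}), and Proposition \ref{prop:Phi}.4, with $T=-\log\rho'$ and $m(s)=ar(s)$.

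For part 2), let $f_r=p_r/p_0$ and $\eta=\sqrt{\rho'/\rho}$. Regard $K^n_\eta$ as a self-adjoint averaging operator with respect to $p_0$. Then $f_{\rho'}=K^n_\eta f_{\eta\rho}$ and $f_{\eta\rho}=K^n_\eta f_\rho$. By Jensen's inequality,
\begin{equation}\label{jensen}
\mathbb{E}_{p_0}[f_\rho\log f_{\rho'}]\geq\mathbb{E}_{p_0}[f_\rho K^n_\eta\log f_{\eta\rho}]=\mathbb{E}_{p_0}[f_{\eta\rho}\log f_{\eta\rho}]\geq0.
\end{equation}
The left side equals $n(G(\rho)-d)$.

For part 3), first let $\rho'\geq\rho$. Since $\Delta(\bar a,\rho)\leq c(\bar a)-c(b)=\Delta(a,\rho)$, we have $\bar a\leq a$. Moreover $c(a)-c(\bar a)=c(a\rho)-c(b)$ and $b\leq\bar a$. As $c$ is increasing and convex, $0\leq a-\bar a\leq a\rho-b$. The maximum defining $\Theta(a,a\rho;\rho')$ is attained at some $t=-\tau\leq0$, and there
\[
[\ell(a\rho,t)-\ell(a,\rho't)]-[\ell(b,t)-\ell(\bar a,\rho't)]=(a-\bar a)\artanh(\rho'\tau)-(a\rho-b)\artanh\tau\leq0.
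\]
Thus $\Theta(a,a\rho;\rho')\leq\Theta(\bar a,b;\rho')$, and part 1) applies.

Finally let $\rho'<0$ and $T=-\log|\rho'|$. By symmetry $nd=D(p_{-\rho}\|p_{e^{-T}})$. Let $m(s)$ be as in Proposition \ref{prop:Phi}.4 with $m_0=\bar a$ and $m_T=-b$, and let $T'$ be its unique zero. Use (\ref{flow}) with
\[
r(s)=m(s)/\bar a\quad\text{on }[0,T'],\qquad r(s)=\rho\,m(s)/b\quad\text{on }[T',T].
\]
On both pieces $v=-\dot m/m$. The first piece is the path (\ref{path}) with endpoint $0$ and duration $T'$. So (\ref{compare}) bounds its cost by $\int_0^{T'}\Phi(v,\psi(m))ds$.

For the second piece, $|r(T-s)|/\rho$ is the path (\ref{path}) with endpoint $0$ and duration $T-T'$. Apply (\ref{compare}) to the input distribution $p_\rho$, whose production function is $\sigma(\rho\,\cdot)$ and whose parameter $\bar a$ is $b$. This gives
\[
\int_{T'}^T\Phi(|v|,\sigma(r))\,ds\leq\int_{T'}^T\Phi(|v|,\psi(m))\,ds.
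\]
Here $v=-|v|$. By Proposition \ref{prop:Phi}.3 and (\ref{production}), replacing $|v|$ by $v$ adds $G(\rho)$ to the left side and $c(b)$ to the right side, and these are equal. Adding the two pieces and using Proposition \ref{prop:Phi}.4, we obtain $d\leq\Theta(\bar a,-b;|\rho'|)=\Theta(\bar a,b;\rho')$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{thm1}]
Only the converse remains. We first extract one large bin, as in \cite{CHJL}, and then find an intermediate correlation at which the detector is undecided on that bin.

Let $(E_0,E_1)\in\mathcal{E}(R)$, fix $\delta>0$, and take a sequence of codes as in Definition \ref{def}. By Markov's inequality there is a constant $\gamma$ such that, for large $n$, at least a fraction $1/\gamma$ of the sequences $x^n$ have both of the following properties:
\begin{itemize}
\item the description of $x^n$ has at most $n(R+2\delta)\log_2e$ bits;
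\item for $j=0,1$, the error probability given $x^n$ under hypothesis $j$ is at most $\gamma P_{e,j}$.
\end{itemize}
There are at most $e^{n(R+2\delta)}$ such descriptions. Hence one of them is shared by a set $\mathcal{A}'$ of at least $2^ne^{-n(R+2\delta)}/\gamma$ such sequences. Let $\mathcal{B}$ be its acceptance set.

For large $n$ and $x^n\in\mathcal{A}'$, the probability $K^n_\rho(\mathcal{B}|x^n)$ is above $1/2$ at $\rho=\rho_0$ and below $1/2$ at $\rho=\rho_1$. It is $n/2$-Lipschitz in $\rho$. So it lies in $[1/3,2/3]$ at some point of a fixed grid of $O(n)$ points in $[\rho_1,\rho_0]$. Choosing the most frequent grid point $\rho$, we obtain a set $\mathcal{A}\subseteq\mathcal{A}'$ with
\[
|\mathcal{A}|\geq2^ne^{-n(R+3\delta)},\qquad \tfrac13\leq K^n_\rho(\mathcal{B}|x^n)\leq\tfrac23\quad\text{for all }x^n\in\mathcal{A}.
\]
Let $\mu$ be uniform on $\mathcal{A}$, so that $G(1)\leq R+3\delta$.

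Let $\mathcal{B}^+$ be the Hamming neighborhood of $\mathcal{B}$ of radius $n^{2/3}$. The blowing-up lemma \cite[Chapter 5]{CK11} gives $p_\rho(\mathcal{B}^+)\to1$. Since $K_{\rho_1}$ has positive entries and a Hamming ball of this radius has $e^{o(n)}$ points, $p_{\rho_1}(\mathcal{B}^+)\leq e^{o(n)}p_{\rho_1}(\mathcal{B})\leq e^{o(n)}P_{e,1}$. By data processing,
\[
D(p_\rho\|p_{\rho_1})\geq-p_\rho(\mathcal{B}^+)\log p_{\rho_1}(\mathcal{B}^+)-\log2.
\]
The same argument applies to the complement of $\mathcal{B}$ and $\rho_0$. Therefore
\begin{equation}\label{extract}
E_j-\delta\leq\frac1nD(p_\rho\|p_{\rho_j})+o(1),\qquad j=0,1.
\end{equation}

If $\rho_1\geq0$, part 1) of Theorem \ref{thm2} bounds the two divergences by $\Theta(a,a\rho;\rho_j)$, with the same $a$. Part 2) bounds the one for $j=1$ by
\[
G(\rho)=G(1)-\Delta(a,\rho)\leq R+3\delta-\Delta(a,\rho).
\]
Since the divergence is nonnegative, this also shows that $\Delta(a,\rho)\leq R+3\delta$.

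If $\rho_1<0\leq\rho$, part 3) bounds the two divergences by $\Theta(\bar a,b;\rho_j)$. Here $c(\bar a)\leq R+3\delta$ and $b=\bar a\tilde\rho$ for some $\tilde\rho\in[0,\rho]$. If $\rho<0$, changing the sign of $Y$ gives the same conclusion with $-b$ in place of $b$ and $\tilde\rho\in[\rho,0]$.

In every case, letting $n\to\infty$ and then $\delta\to0$ along subsequences on which the parameters converge yields (\ref{region}).
\end{IEEEproof}

\section{Binary Symmetric and Gaussian Sources: The Stein Exponent}\label{stein}

The two hypotheses now play different roles. By changing the sign of $Y$ we may still assume $\rho_0\geq0$.

\begin{theorem}\label{thm3}
For both the binary and the Gaussian source, and every $R>0$,
\begin{equation}\label{theta}
\theta(R)=\begin{cases}
\displaystyle\max_{a:\,c(a)\leq R}\Theta(a,a\rho_0;\rho_1)&\text{if }\rho_1\leq0,\\[3mm]
\displaystyle\max_a\,\min\{\Theta(a,a\rho_0;\rho_1),\,R-\Delta(a,\rho_0)\}&\text{if }0<\rho_1<\rho_0,\\[3mm]
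\displaystyle\max_{a:\,\Delta(a,\rho_0)\leq R}\Theta(a,a\rho_0;\rho_1)&\text{if }\rho_1>\rho_0.
\end{cases}
\end{equation}
Fixed-rate codes achieve this exponent.
\end{theorem}
Remark: The first line is Han's bound \cite{Han87} and the second is the bound of \cite{SHA94}. The third uses the sharper analysis of binning in \cite{HK18,KW23}.

\begin{IEEEproof}
For the binary source, achievability is Proposition \ref{prop:ach} with $\rho$ equal to the null correlation, after relabeling if necessary. For the converse, the argument leading to (\ref{extract}) applies for $j=1$ with $\rho=\rho_0$ and $\mathcal{A}=\mathcal{A}'$. Theorem \ref{thm2} then gives (\ref{theta}). In the first line we also use $\Theta(\bar a,b;\rho_1)\leq\Theta(\bar a,\bar a\rho_0;\rho_1)$, which holds because $\bar a\rho_1\leq0\leq b\leq\bar a\rho_0$.

For the Gaussian source, achievability is shown in Appendix \ref{app:gauss}. The converse follows the plan of Theorem \ref{thm2}, except that the path must change the scale of the output as well as its noise level.

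\textit{Step 1: reductions.} Let $Y_r^n$ be the output of $K_r^n$ with input $X^n$, and put
\[
d=\frac1nD(P_{MY^n_{\rho_0}}\|P_{MY^n_{\rho_1}}),\qquad G(r)=\frac1nI(M;Y_r^n).
\]
Then $G(1)\leq H(M)/n\leq R_n$, and data processing gives $-(1-P_{e,0})\log P_{e,1}\leq nd+\log2$. The right side of (\ref{theta}) is continuous in $R$, so it suffices to show that $d$ is at most its value at $R_n$.

Let $f_m(x^n)=\Pr\{M=m|x^n\}/\Pr\{M=m\}$. Replace $f_m$ by $\epsilon+(1-\epsilon)K^n_{1-\epsilon}f_m$. This defines a randomized encoder with the same distribution of $M$. As $\epsilon\to0$, the two joint laws in $d$ converge in total variation to the original ones. By lower semicontinuity of divergence, we may thus assume that every $f_m$ is smooth, bounded away from zero, and bounded together with its derivatives. This justifies the differentiations and integrations by parts below. We also assume that $M$ is not independent of $X^n$, since otherwise $d=0$.

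If $0<\rho_1<\rho_0$, then (\ref{jensen}), applied given $M$, shows that $d\leq G(\rho_0)$. It is therefore enough to prove
\begin{equation}\label{goal}
d\leq\Theta(a,a\rho_0;\rho_1),
\end{equation}
where $a\in(0,1)$ is defined by $\Delta(a,\rho_0)=G(1)-G(\rho_0)$ if $\rho_1>0$, and by $c(a)=G(1)$ if $\rho_1\leq0$. By continuity we may assume $\rho_0>0$ and $\rho_1\neq0$. Put $T=-\log|\rho_1|$ and $\tilde\rho=\rho_0\operatorname{sgn}\rho_1$. By symmetry we may replace $(\rho_0,\rho_1)$ by $(\tilde\rho,e^{-T})$ on both sides of (\ref{goal}).

\textit{Step 2: single crossing.} Let $N^n$ be independent standard Gaussian noise. Let $nJ(t)$ be the Fisher information of $X^n+\sqrt tN^n$ given $M$, and put $J_a(t)=1/(1-a^2+t)$. Set $t_1=\rho_0^{-2}-1$. Let $t^*=t_1$ if $\rho_1>0$, and $t^*=\infty$ if $\rho_1<0$. De Bruijn's identity reads
\[
\frac{d}{dt}G\big((1+t)^{-1/2}\big)=\frac12\Big[\frac1{1+t}-J(t)\Big].
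\]
Together with the definition of $a$, it gives
\begin{equation}\label{balanceg}
\int_0^{t^*}[J(t)-J_a(t)]\,dt=0.
\end{equation}
The Fisher information inequality \cite{Stam59}, in conditional form, gives $J(t+t')\leq\lambda^2J(t)+(1-\lambda)^2/t'$ for every $\lambda$. Optimizing $\lambda$ shows that $1/J(t)-t$ is nondecreasing. Hence there is $t_0\in(0,t^*)$ such that $J\geq J_a$ on $(0,t_0)$ and $J\leq J_a$ on $(t_0,\infty)$.

\textit{Step 3: the one-letter bridge.} Let $(U,Z_0,Z_T)$ be centered Gaussian with unit variances, $\mathbb{E}UZ_0=a$, $\mathbb{E}UZ_T=a\tilde\rho$, and $\mathbb{E}Z_0Z_T$ equal to the minimizing $z$ in $\Theta(a,a\tilde\rho;e^{-T})$. The first-order condition for $z$ says that the $(Z_0,Z_T)$ entry of the inverse covariance matrix is $-e^{-T}/(1-e^{-2T})$. Thus the density of $Z_T$ given $(U,Z_0)$ has the form
\[
K_{e^{-T}}(z_T|z_0)\,h_T(u,z_T)/h_0(u,z_0),
\]
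with $\log h_T$ a quadratic form. Join $Z_0$ to $Z_T$ by an Ornstein-Uhlenbeck bridge. Given $U$, the result is the Doob transform of $dZ=-Z\,ds+\sqrt2\,dW$ by the solution $h_s$ of the backward equation $\partial_sh+\partial_z^2h-z\,\partial_zh=0$ with terminal value $h_T$. Write $2\partial_z\log h_s=-k(s)z+j(s)u$. Then
\[
dZ=[-(1+k)Z+jU]\,ds+\sqrt2\,dW,
\]
and by Girsanov's formula
\begin{equation}\label{girsanov}
\Theta(a,a\tilde\rho;e^{-T})=\frac14\int_0^T\mathbb{E}(-kZ_s+jU)^2\,ds.
\end{equation}

Let $m(s)=\mathbb{E}UZ_s$ and $V(s)=\operatorname{Var}(Z_s|U)$. The backward equation and the stochastic differential equation give
\[
\frac{dj}{ds}=(1+k)j,\qquad \dot m=-(1+k)m+j,\qquad \dot V=2-2(1+k)V.
\]
Also $m(s)=a[\sinh(T-s)+\tilde\rho\sinh s]/\sinh T$. Where $m\neq0$, define
\[
\alpha=\frac ma,\qquad t=\frac{V}{\alpha^2}-(1-a^2),\qquad v=\frac{\alpha^2\dot t}2.
\]
Then $t(0)=0$ and $t(T)=t_1$. The three differential equations yield
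\begin{equation}\label{vode}
v=1-\frac{Vj}{m},\qquad \dot v=\frac{v^2-1}{V}.
\end{equation}

Suppose $\rho_1>0$, so that $m>0$ throughout. By (\ref{vode}), once $v\leq0$ it remains so, and $t(T)>t(0)$ forces $v(0)>0$. While positive, $v$ moves monotonically away from $1$. Thus $t$ rises through $(0,t_1)$ once and then stays at or above $t_1$. The weight $(1-v)^2/|v|$ is nondecreasing during the rise.

Suppose $\rho_1<0$. Then $m$ has one simple zero, at which $j=\dot m<0$. By (\ref{vode}), $v$ increases from a value above $1$ to $+\infty$ before this zero, and increases from $-\infty$ to a value below $-1$ after it. Thus $t$ rises from $0$ to $\infty$ and then falls to $t_1$. On each branch, $(1-v)^2/|v|$ is a nondecreasing function of $t$.

In both cases $t\geq0$. Let $w(t)$ be the sum of $(1-v)^2/(8|v|)$ over the visits of the path to level $t$. We have shown that $w$ is nonnegative and is nondecreasing on $(0,t^*)$. Step 2 now gives
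\begin{equation}\label{weights}
\int_0^\infty w(t)[J(t)-J_a(t)]\,dt\leq w(t_0)\int_0^{t^*}[J(t)-J_a(t)]\,dt=0.
\end{equation}

\textit{Step 4: growth of the divergence.} Given $M$, let $p$ be the density of $\tilde Z^n=\alpha X^n+\sqrt{\alpha^2t}\,N^n$, and let $q$ be the density of $Y^n_{e^{-s}}$. The coefficient $\alpha^2t=V-\alpha^2(1-a^2)$ is smooth on all of $[0,T]$. We have $p=q$ at $s=0$ and $\mathbb{E}D(p\|q)=nd$ at $s=T$. Where $\alpha\neq0$,
\[
\partial_sp=-\frac{\dot\alpha}{\alpha}\nabla\cdot(zp)+v\nabla^2p,\qquad \partial_sq=\nabla\cdot(zq)+\nabla^2q.
\]
Put $g=\log(p/q)$ and $\zeta=(1+\dot\alpha/\alpha)z+(1-v)\nabla\log p$. Integration by parts gives
\[
\frac d{ds}\mathbb{E}D(p\|q)=\mathbb{E}\big[\zeta\cdot\nabla g-|\nabla g|^2\big]\leq\frac14\mathbb{E}|\zeta|^2.
\]
The terms of $\mathbb{E}|\zeta|^2$ are determined by
\[
\mathbb{E}|\tilde Z^n|^2=n\alpha^2(1+t),\qquad \mathbb{E}[\tilde Z^n\cdot\nabla\log p]=-n,\qquad \mathbb{E}|\nabla\log p|^2=nJ(t)/\alpha^2.
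\]
For $n=1$ and $M$ replaced by $U$, the same formulas hold with $J_a$ in place of $J$. In that case $\nabla\log p=-(z-mU)/V$, so $\zeta=-kz+jU$ by (\ref{vode}). Comparing with (\ref{girsanov}), we obtain
\[
d\leq\Theta(a,a\tilde\rho;e^{-T})+\int_0^T\frac{(1-v)^2}{4\alpha^2}[J(t)-J_a(t)]\,ds.
\]
Since $ds=\alpha^2|dt|/(2|v|)$, the last integral is the left side of (\ref{weights}). This proves (\ref{goal}).
\end{IEEEproof}

\section{Example}\label{example}

Consider the binary source with crossover probabilities $\pi_j=(1-\rho_j)/2$, where $\pi_0\leq\frac12$. A detector that sees $X^n$ attains the Stein exponent $\Theta(1,\rho_0;\rho_1)=D(\pi_0\|\pi_1)$. By (\ref{Thetab}), $\Theta$ is jointly convex in $(a,b)$ and vanishes at $(0,0)$. So $\Theta(a,a\rho_0;\rho_1)\leq aD(\pi_0\|\pi_1)$, and the full exponent requires $a=1$. By Theorem \ref{thm3}, the least rate that attains it is
\[
R^*=\begin{cases}
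H_b(\pi_0)&\text{if }\pi_1<\pi_0,\\
H_b(\pi_0)+D(\pi_0\|\pi_1)&\text{if }\pi_0<\pi_1<\frac12,\\
\log2&\text{if }\pi_1\geq\frac12.
\end{cases}
\]
In the first case, lossless testing costs exactly the Slepian-Wolf limit, although it asks for only one bit of information. In the second it costs strictly more. For $\pi_0=0.05$ and $\pi_1=0.25$, the Slepian-Wolf limit is $0.199$ nats and $R^*=0.343$ nats.

For either source, as $a\to0$,
\[
c(a)\sim\frac{a^2}2,\qquad \Theta(a,a\rho_0;\rho_1)\sim\frac{a^2(\rho_0-\rho_1)^2}{2(1-\rho_1^2)}.
\]
Hence the slope at zero rate, which was studied in \cite{HLPS19,KW24}, is
\[
\lim_{R\downarrow0}\frac{\theta(R)}R=(\rho_0-\rho_1)^2\times\begin{cases}
(1-\rho_1^2)^{-1}&\text{if }\rho_1\leq0,\\
(1-\rho_0\rho_1)^{-2}&\text{if }0<\rho_1<\rho_0,\\
(1-\rho_0^2)^{-1}(1-\rho_1^2)^{-1}&\text{if }\rho_1>\rho_0.
\end{cases}
\]
For the Gaussian source with $\rho_0=0.9$ and $\rho_1=0.5$, the slope is $0.529$. Quantization alone gives $0.213$, and the converse of \cite{RW12} gives $0.64$.

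\section{Concluding Remarks}\label{conclusion}

We have determined the reliability function of distributed hypothesis testing for the doubly symmetric binary source, and the Stein exponent for the Gaussian source, at all rates.

The method does not determine the reliability function of Slepian-Wolf decoding itself. A decoding error depends on the likelihood of the sequences in a bin other than the true one, and this is where the packing problem enters. A detection error depends on the likelihood of the whole bin, which evolves under the noise semigroup.

The tradeoff between the two exponents for the Gaussian source is not settled here, and neither are general finite sources. For the latter a different formula will be needed, since random binning can be suboptimal \cite{Watanabe22}.

\appendices

\section{Proof of Proposition \ref{prop:ach}}\label{app:ach}
By continuity and the slack $\delta$ in Definition \ref{def}, we may assume $a>0$ and $\rho_1<\rho<\rho_0$. Choose integers $k_n$ of the same parity as $n$ with $|k_n|\leq n$ and $k_n/n\to a$. Draw $\lceil e^{n(c(a)+\delta)}\rceil$ independent uniform words, and divide them as evenly as possible among $\lceil e^{n(R+2\delta)}\rceil$ bins. The encoder sends the bin of the first word $u^n$ with $\langle u^n,X^n\rangle=k_n$. The probability that no such word exists is doubly exponentially small. The detector accepts if some word in the bin has inner product at least $na\rho$ with $Y^n$.

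By (\ref{chernoff}), the selected word fails this test under hypothesis $0$ with probability at most $e^{-n\Theta(a,a\rho;\rho_0)+o(n)}$. It passes under hypothesis $1$ with probability at most $e^{-n\Theta(a,a\rho;\rho_1)+o(n)}$.

If $c(a)\leq R$, the bin contains no other word. Otherwise $\rho_1\geq0$. Given $X^n$, $Y^n$, and the selected index, the law of any other word is at most twice the uniform law, since it is conditioned at worst on an event of probability at least $1/2$. So each other word passes with probability at most $2e^{-nc(a\rho)}$. Together they contribute at most $4e^{-n(R-\Delta(a,\rho)+\delta)}$ to $P_{e,1}$. By Markov's inequality, some codebook has both error probabilities at most three times their averages.

\section{Proof of Proposition \ref{prop:Phi}}\label{app:Phi}
The objective in (\ref{Phi}) is strictly concave in $\xi$, and its maximizer satisfies
\begin{equation}\label{stationary}
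vm=m\cosh\xi+\sinh\xi.
\end{equation}
Write $m=\tanh x$ and define $y$ by $\sinh y=v\sinh x$. Then $\xi=y-x$. With $S=\cosh y/\cosh x=\sqrt{1+(v^2-1)m^2}$,
\[
2\Phi(v,\psi(m))=vm(y-x)-S+1.
\]
Replacing $v$ by $-v$ replaces $y$ by $-y$, which gives part 3). As a maximum of affine functions, $\Phi$ is convex in $v$, and $\partial_v\Phi=m\xi/2$. This gives part 2).

For part 1), fix $v$ and let $x>0$. By the envelope theorem, $2\partial_\sigma\Phi=A(x)/B(x)$, where
\[
A(x)=v\xi-\sinh\xi,\qquad B(x)=\psi'(m)=x+\sinh x\cosh x.
\]
We have $A(0)=B(0)=0$ and $B'=2\cosh^2x$. From (\ref{stationary}), $v-\cosh\xi=(v-S)\cosh^2x$. Also $d\xi/dx=(v-S)/S$. Hence
\[
\frac{A'(x)}{B'(x)}=\frac{(v-S)^2}{2S}.
\]
As $x$ increases, $S$ moves monotonically from $1$ toward $|v|$, and $(v-S)^2/S$ decreases whenever $S>0$ moves toward $|v|$. So $A'/B'$ is nonnegative and nonincreasing. The same is then true of its running weighted average $A/B$.

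For part 4), write $m(s)=\lambda_1e^{-s}+\lambda_2e^s$. The polynomial $\lambda_1\kappa^2-\kappa+\lambda_2$ takes the values $e^{-T}(m_T\mp1)$ at $\kappa=\pm e^{-T}$. It therefore has a root $\kappa$ with $|\kappa|<e^{-T}$. Put $t=\kappa e^s$ and $\xi=-2\artanh t$. Then
\[
(m+\dot m)+t^2(m-\dot m)=2t,
\]
which is (\ref{stationary}) with $vm=-\dot m$. Consequently
\[
\Phi\big(-\dot m/m,\psi(m)\big)=\dot m\artanh t+\frac{mt-t^2}{1-t^2}=\frac d{ds}\ell(m(s),t(s)).
\]
The integral equals $\ell(m_T,t(T))-\ell(m_0,e^{-T}t(T))$, which is at most $\Theta(m_0,m_T;e^{-T})$ by (\ref{Thetab}).

\section{Achievability in Theorem \ref{thm3} for the Gaussian Source}\label{app:gauss}
Fix $a\in(0,1)$ with $\Delta(a,\rho_0)\leq R$, and with $c(a)\leq R$ if $\rho_1\leq0$. Fix small $\delta,\eta>0$, and let $\hat\rho$ denote the cosine of the angle between two vectors. Draw $\lceil e^{n(c(a)+\delta)}\rceil$ independent words uniformly from the sphere, and bin them as in Appendix \ref{app:ach}.

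The encoder sends the bin of the first word with $\hat\rho(u^n,X^n)\in[a,a+\eta]$. If there is none, or if $|X^n|^2/n$ is not within $\eta$ of $1$, it sends a special message that forces rejection. The detector accepts if $|Y^n|^2/n$ is within $\eta$ of $1$ and the \textit{largest} value of $\hat\rho(u^n,Y^n)$ over the bin is within $2\eta$ of $a\rho_0$.

A spherical cap $\{\hat\rho\geq b\}$ with $b\geq0$ has measure $e^{-nc(b)+o(n)}$. Hence the encoder succeeds with probability tending to one. Also, for $\eta$ small relative to $\delta$, the probability that an unselected word of the bin reaches $a\rho_0-2\eta$ is at most $e^{-n(R-\Delta(a,\rho_0)+\delta/2)}$ for large $n$. Under hypothesis $0$, the selected word lies in the acceptance window with probability tending to one. Thus $P_{e,0}\to0$.

Now consider hypothesis $1$, and fix $u^n$ and $x^n$ on the sphere of radius $\sqrt n$ with $\hat\rho(u^n,x^n)=a$. The set of $y^n$ for which $(\langle u^n,y^n\rangle,\langle x^n,y^n\rangle,|y^n|^2)/n$ is close to $(b,z,1)$ has volume, on the exponential scale,
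\[
\Big[2\pi e\,\frac{1-a^2-b^2-z^2+2abz}{1-a^2}\Big]^{n/2}.
\]
Multiplying by the channel density on this set gives the exponent in brackets in (\ref{Thetag}). So the event that $|Y^n|^2/n$ is close to $1$ and $\hat\rho(u^n,Y^n)$ is close to $b$ has exponent $\Theta(a,b;\rho_1)$. The following exponents hold up to terms that vanish with $\eta$.
\begin{itemize}
\item If $\rho_1\leq0$, the bin contains only the selected word, and the exponent of $P_{e,1}$ is at least $\Theta(a,a\rho_0;\rho_1)$.
\item If $0<\rho_1<\rho_0$, acceptance requires the selected word or some other word to lie in the window. The exponent is at least $\min\{\Theta(a,a\rho_0;\rho_1),R-\Delta(a,\rho_0)\}$.
\item If $\rho_1>\rho_0$, acceptance requires the selected word to lie in or below the window. The exponent is at least $\inf_{b\leq a\rho_0}\Theta(a,b;\rho_1)=\Theta(a,a\rho_0;\rho_1)$.
\end{itemize}
Fixing a codebook by Markov's inequality and letting $\eta$ and $\delta$ tend to zero completes the proof.

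\end{document}
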